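# Polynomial mixing for the low-temperature Ising model with plus boundary conditions in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ and all sufficiently low temperatures, we prove that Ising Glauber dynamics with plus boundary conditions mixes in polynomial time on every finite subset of $\mathbb Z^d$. The bound is uniform in the temperature. It implies stretched-exponential relaxation in the plus phase and, by a theorem of Gheissari and Sly, rapid phase ordering in every dimension.

## 1. Introduction

For finite $V\subset\mathbb Z^d$ and $\xi\in\{\pm1\}^{\mathbb Z^d}$, let $\mu_V^\xi$ be the Ising measure on configurations equal to $\xi$ off $V$. Its weights are $\exp(\beta\sum\sigma_u\sigma_v)$, the sum running over edges that meet $V$. Glauber dynamics resamples each spin of $V$ at rate one from its conditional law. We write $t_{\rm mix}(\Lambda)$ and ${\rm gap}(\Lambda)$ for the worst-case total-variation mixing time and the spectral gap when $V=\Lambda$ and $\xi\equiv+1$.

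Lifshitz's law predicts that a cube of side $n$ mixes in time about $n^2$ at low temperature. Proving any polynomial bound is a long-standing problem; see [LP, Open Problems, Question 1] and [GS, §1.2].

**Previous results.**

- For $d=2$, Martinelli [M] proved the bound $\exp(n^{1/2+o(1)})$, Martinelli and Toninelli [MT] proved $\exp(n^{o(1)})$, and Lubetzky, Martinelli, Sly and Toninelli [LMST] proved $n^{O(\log n)}$. Ganguly and Gheissari [GG] recently obtained $n^{C(\beta)}$ for all $\beta>\beta_c$, using the random-walk representation of planar interfaces.
- For $d\ge3$ at zero temperature, the bound $n^2(\log n)^{C}$ is due to Caputo, Martinelli, Simenhaus and Toninelli [CMST] for $d=3$ and to Lacoin [L] for $d\ge4$.
- For $d\ge3$ at a fixed low positive temperature, the best bound we know of is Sugimine's [S], of the form $\exp(Cn^{d-2}(\log n)^2)$. A quasi-polynomial bound appears as a hypothesis in [GS], and is verified there only for $d=2$.

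**Theorem 1.** *For every $d\ge3$ there are $\beta_0$ and $C$, depending only on $d$, such that for all $\beta\ge\beta_0$ and all finite nonempty $\Lambda\subset\mathbb Z^d$,*
$$\max\{t_{\rm mix}(\Lambda),\ {\rm gap}(\Lambda)^{-1}\}\le(2|\Lambda|)^C .$$

**Corollary 2.** *For $d\ge3$ and $\beta\ge\beta_0$, the dynamics $(X_t)$ on $\mathbb Z^d$ started from the plus phase satisfies $|{\rm Cov}(X_0(0),X_t(0))|\le Ce^{-t^c}$, with $C,c>0$ depending only on $d$.*

**Corollary 3.** *For $d\ge3$ there is $p_0<1$ such that the following holds for all $p>p_0$ and $\beta>\beta_0$. Start the dynamics on $(\mathbb Z/n\mathbb Z)^d$ from i.i.d. spins that are $+1$ with probability $p$. With probability $1-o(1)$ over the initial state, the law at every time $t\in[n^{o(1)},e^{\Omega(n^{d-1})}]$ is within $n^{-10}$ in total variation of the Gibbs measure conditioned on nonnegative magnetization.*

We do not obtain the Lifshitz exponent $2$, and we do not reach the critical temperature.

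**Method and credit.** The starting point is an idea of El Alaoui, Eldan, Gheissari and Piana [EEGP] for the random field Ising model. One discards rare large defects and proves only a *weak* Poincaré inequality. One then chains such inequalities along measures that differ by one vertex at a time. In [GG] this scheme is combined with censoring to bound a worst-case mixing time.

We apply the scheme to a single function, the slowest eigenfunction, which turns out to have a small Dirichlet form under *every* boundary condition. We may therefore carry an interface across $\Lambda$ inside an ambient system of our choice. We choose lexicographic boundary conditions, for which the only large-scale fluctuations of the interface lie along a line. We then translate the whole configuration by one lattice unit, one thin slab at a time.

Increasing eigenfunctions appear in [N], and the exchange of disagreement clusters in [B]. Lemma 2.3 is a conditional version of an argument of Galanis and Štefankovič [GŠ]. Section 5 iterates Dobrushin's wall expansion [D, HKZ] through all codimensions; see [BEF] for steps in three dimensions. It also uses the positivity device of [DKS].

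**Conventions.** The constants $C,c>0$ depend only on $d$ and may change from line to line. We assume throughout that $\beta\ge\beta_0(d)$ is large. Distances are in $\ell^\infty$, and two sets *touch* if their distance is at most $1$. *Slice $j$* is $\{v:v_1=j\}$. The *width* of a set is the largest number of its sites in one slice. Its *shadow* is its projection onto the last $d-1$ coordinates. Finally, $\nabla_vf(\sigma)=f(\sigma^{v,+})-f(\sigma^{v,-})$.

## 2. General tools

**Lemma 2.1.** *Let $\lambda={\rm gap}(\Lambda)$. There is an increasing function $\varphi$ of $\sigma_\Lambda$, with $\varphi(+)-\varphi(-)=1$, such that*
$$\sum_{v\in V}\mu_V^\xi|\nabla_v\varphi|\le 2e^{2d\beta}\sqrt{|\Lambda|\lambda}$$
*whenever $V\supset\Lambda$ and $\xi$ is arbitrary, or $V\subset\Lambda$ and $\xi$ is constant.*

*Proof.* The generator is
$$\mathcal L_V^\xi f=\sum_{v\in V}(p_v-\mathbf 1_{\sigma_v=+1})\nabla_vf,\qquad p_v=\tfrac12+\tfrac12\tanh\Big(\beta\sum_{u\sim v}\sigma_u\Big).$$
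Put $\mathcal L=\mathcal L_\Lambda^+$. Increasing functions span all functions, so some increasing $f$ has a nonzero projection $\varphi$ onto the eigenspace of $-\lambda$. The semigroup preserves monotonicity, so $\varphi=\lim_{t\to\infty} e^{\lambda t}(e^{t\mathcal L}f-\mu_\Lambda^+f)$ is increasing. Normalize its oscillation to be $1$. Since it has mean zero, $|\mathcal L\varphi|\le\lambda$.

Suppose that $V=\Lambda$, or that $V\subset\Lambda$ and $\xi\equiv-1$. Passing from $\mathcal L\varphi$ to $\mathcal L_V^\xi\varphi$ lowers the $p_v$ and deletes nonnegative terms. Hence $\mathcal L_V^\xi\varphi\le\lambda$, and the Dirichlet form satisfies
$$\sum_{v\in V}\mu_V^\xi\big[p_v(1-p_v)(\nabla_v\varphi)^2\big]=\mu_V^\xi\big[(\max\varphi-\varphi)\,\mathcal L_V^\xi\varphi\big]\le\lambda .$$
If $V\subset\Lambda$ and $\xi\equiv+1$, the deleted terms are nonpositive. Then $-\mathcal L_V^+\varphi\le\lambda$, and the Dirichlet form equals $\mu_V^+[(\varphi-\min\varphi)(-\mathcal L_V^+\varphi)]\le\lambda$. The case $V\supset\Lambda$ follows by conditioning on the spins off $\Lambda$.

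To conclude, use $p_v(1-p_v)\ge e^{-4d\beta}/4$ and Cauchy–Schwarz. ∎

For two configurations let $\mathcal D=\{v:\sigma_v\ne\sigma'_v\}$. Components of $\mathcal D$ and paths in $\mathcal D$ are nearest-neighbour.

**Lemma 2.2 (exchange).** *Let $\sigma,\sigma'$ be independent with laws $\mu_V^\xi$ and $\mu_{V'}^{\xi'}$. Alternatively, let them be conditionally independent samples of one Ising measure given their common spins on a set $A$. Let an event $E$ and a set $U\subset\mathcal D$ be functions of $\mathcal D$. Suppose that, on $E$, we have $U\subset V\cap V'$ and at most $\ell$ edges join $U$ to $\mathcal D\setminus U$. Then exchanging the two configurations on $U$ is an involution of $E$ that changes probabilities by a factor at most $e^{4\beta\ell}$.*

*Proof.* The exchange preserves $\mathcal D$ and all common spins. For an edge with $u\in U$ and $v\notin U$, it changes $\sigma_u\sigma_v+\sigma'_u\sigma'_v$ by $(\sigma'_u-\sigma_u)(\sigma_v-\sigma'_v)$. The contributions of all other edges are unchanged. ∎

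**Lemma 2.3 (weak Poincaré inequality).** *Let $\nu=\mu_V^\xi$, and let $f$ be a function of $\sigma_S$ with oscillation at most $1$. Let $\sigma,\sigma'$ be conditionally independent samples of $\nu$ given the spins on $A$. Then*
$$\nu\big|f-\nu(f\mid\sigma_A)\big|\le e^{8d\beta\ell}\sum_{v\in V}\nu|\nabla_vf|+\mathbb P(\text{some component of $\mathcal D$ meeting $S$ has width}>\ell).$$

*Proof.* The left side is at most $\mathbb E|f(\sigma)-f(\sigma')|$. Let $E$ be the event that all components meeting $S$ have width at most $\ell$. List their sites component by component, and slice by slice within each component, by a rule depending only on $\mathcal D$. Let $U_v$ be the set of sites preceding $v$.

Every edge from $U_v$ to $\mathcal D\setminus U_v$ has an endpoint in the current slice of the current component. So on $E$ there are at most $2d\ell$ such edges. Telescoping gives
$$|f(\sigma)-f(\sigma')|\le\sum_{v\in S\cap\mathcal D}|\nabla_vf(\sigma^{U_v})|,$$
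where $\sigma^{U}$ is $\sigma$ flipped on $U$. For each $v$, apply Lemma 2.2 on $E\cap\{v\in\mathcal D\}$. ∎

## 3. The interface measure

Define
$$g(v)=+1\iff(v_d,v_{d-1},\dots,v_2)\ge_{\rm lex}0,$$
and $g(v)=-1$ otherwise. For $d=3$ this is a flat interface with one straight step. In every dimension, translation by $e_2$ changes $g$ only on the first coordinate axis.

In Section 5 we construct a translation-invariant collection of *defects*. A defect is a nonempty set $D\subset\mathbb Z^d$ together with an integer *size* $s\ge1$. They satisfy
$$\operatorname{diam}D\le s,\qquad|{\rm shadow}(D)|\le s,\qquad\#\{\text{defects of size $s$ containing a given site}\}\le C^s.\tag{3.1}$$

Fix a large even integer $L$. A random finite family of defects, with repetitions allowed, is *sparse* if for every list $(D_1,s_1),\dots,(D_n,s_n)$,
$$\mathbb P(\text{the list is realized by $n$ distinct members})\le CL\,e^{-c\beta(s_1+\dots+s_n)}.\tag{3.2}$$

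**Proposition 3.1.**

*(i) There is a finite box $Q=[-L,L]\times\prod_{i=2}^d[-N_i,N_i]$, with all $N_i\ge100L$, for which the following holds. A sample of $\mu:=\mu_Q^g$ can be coupled with a sparse family of defects and a random function $h:\mathbb Z\to\mathbb Z$ vanishing off $[-L,L]$, so that:*

- *(a) with probability at least $1-e^{-\beta L}$, the sample agrees outside the defects with its* background *$v\mapsto g(v-h(v_1)e_2)$;*
- *(b) for $1\le m\le L$, with probability at least $1-CL^2e^{-c\beta m}$, we have $|h(i)-h(j)|\le m$ whenever $|i-j|\le m$.*

*(ii) For $V\subset[-L,L]^d$, a sample of $\mu_V^\pm$ can be coupled with a sparse family of defects outside which it equals the constant background $\pm1$.*

We prove this in Section 5.

Consider any coupling of two such samples, each possibly translated by a vector orthogonal to $e_1$. Pool their defects, and join two defects if they touch. A *clump* is the union of the defects in one component of this graph. Put $W_n=[-L,L]\times[-nL,nL]^{d-1}$.

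**Lemma 3.2.** *There are $C_2,c_2$ such that, for $1\le m\le L/100$, the following event $\mathcal G_m$ has probability at least $1-\varepsilon(m)$, where $\varepsilon(m)=L^{C_2}e^{-c_2\beta m}$.*

- *(G1) The events in (a) and (b) hold for each sample of type (i). In particular $|h|\le2L$.*
- *(G2) Let $I\subset[-50L,50L]^{d-1}$ be any axis-parallel segment with at most $20m$ sites. The clumps touching $\mathbb Z\times I$ contain in total at most $m$ sites of each slice $j\in[-L,L]$.*
- *(G3) A clump containing a site $v\in W_{50}$ lies within distance $2m$ of $v$.*

*Proof.* Fix $j$ and $I$. A *chain* is a sequence of defects in which the first meets slice $j$ and each later one touches its predecessor. Its mass is the sum of the sizes, and its shadow is the union of the shadows. By (3.1), the shadow of a chain of mass $s$ has at most $s$ points. Also, at most $C^s$ chains of mass $s$ have a given point in their shadow: choose the sizes, then a site of the first defect in slice $j$, then the defects in order.

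A *system* is a collection of chains whose shadows, together with $I$, form a connected family under touching. There are at most $C^{S+|I|}$ systems of total mass $S$. To see this, explore the points within distance $1$ of $I$ or of a shadow already found. At each point, record the new chains whose shadows contain it. At most $3^d(S+|I|)$ points are explored, and the recorded masses sum to $S$, so there are at most $C^{S+|I|}$ possible records.

If a system of mass $S$ is realized by distinct pooled defects, one of the two samples supplies at least half the mass. By (3.2), this has probability at most $2^{S+1}CLe^{-c\beta S/2}$. Now sum over $S>m$, $j$ and $I$. Outside an event of probability $L^Ce^{-c\beta m}$, every realized system has mass at most $m$.

Applying this to single chains starting at $v$, with $I$ the shadow of $v$, gives (G3).

For (G2), take a spanning tree of the defects in the relevant clumps, with $\mathbb Z\times I$ added as its root. Repeatedly remove non-root leaves that miss slice $j$. The remaining defects include all those meeting slice $j$. They split into disjoint paths, each starting at a leaf, and these paths form a system. Their total size is therefore at most $m$, which gives (G2). ∎

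Let $\Delta$ be the set where the two backgrounds differ. On $\mathcal G_m$ the clumps cover $\mathcal D\setminus\Delta$, and distinct clumps do not touch. Therefore:
$$\text{a path in $\mathcal D$ that starts off $\Delta$ stays in one clump until it hits $\Delta$.}\tag{3.3}$$

## 4. The spectral gap

Let $\Lambda\subset[-L/2,L/2]^d$, and take $\varphi$ and $\lambda$ from Lemma 2.1. For $a\in\mathcal A:=\{0\}\times[-10L,10L]^{d-1}$, put $\varphi_a(\sigma)=\varphi(\sigma(\cdot+a))$. By translation, the bound of Lemma 2.1 holds for $\varphi_a$ under $\mu$. Let $(\tau\sigma)_v=\sigma_{v-e_2}$, so that $\varphi_a\circ\tau=\varphi_{a-e_2}$.

### 4.1 Averaging over a slab

For a given $r\ge1$, define
$$A_j=W_{20}\cap\{v_1\le j-r\},\qquad B_j=W_{20}\cap\{v_1\ge j+r\},\qquad G_j=\mu(\varphi_a\mid\sigma_{A_j},\sigma_{B_j}).$$

**Lemma 4.1.** *If $r\le m\le L/100$ and $|j|+r\le L$, then $\mu|\varphi_a-G_j|\le L^Ce^{C\beta m}\sqrt\lambda+\varepsilon(m)$.*

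*Proof.* Take conditionally independent samples given the spins on $A_j\cup B_j$. Equip each with its defects and its function $h$ or $h'$, and assume $\mathcal G_m$.

Since $\Delta\subset W_{20}$, the set $\Delta\cap\mathcal D$ lies in the slab $|v_1-j|<r$. The part of $\Delta$ in slice $j-r$ is a segment on which the samples agree but the backgrounds differ. It is therefore covered by defects, all in one clump. By (G2), $|h(j-r)-h'(j-r)|\le m$. By (G1), it follows that $\Delta\cap\mathcal D\subset\mathbb Z\times I$ for a segment $I$ of at most $6m$ sites.

Consider a component of $\mathcal D$ meeting $\Lambda+a$. By (3.3), either it lies in one clump, or it lies in the union of $\mathbb Z\times I$ and the clumps touching that set. By (G2), its width is at most $7m$. Now apply Lemmas 2.3 and 2.1. ∎

### 4.2 Splicing a configuration with its translate

**Lemma 4.2.** *Let $m\le L/100$ and $|j|<L$. Let $A\subset W_{21}\cap\{v_1\le j-3m\}$ and $B\subset W_{21}\cap\{v_1>j\}$. Let $\sigma,\sigma'$ be independent samples of $\mu$, and put $T=h(j)$ and $T'=h'(j)$. There are events $E_0,E_1$ with $\mathbb P(T=T',E_i^c)\le\varepsilon(m)$ such that, for all $x,y$,*
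$$\mathbb P(\sigma_A=x,\ \sigma_B=y,\ E_0)\le e^{12\beta m}\,\mu(\sigma_A=x)\,\mu(\sigma_B=y),\tag{4.1}$$
$$\mathbb P((\tau\sigma')_A=x,\ \sigma_B=y,\ E_1)\le e^{12\beta m}\,\mu(\sigma_A=x,\ \sigma_B=y).\tag{4.2}$$

*Proof.* For $i\in\{0,1\}$, consider the pair $(\sigma,\tau^i\sigma')$. Let $U$ be the union of the components of $\mathcal D\cap\{-L\le v_1\le j\}$ that meet $A$. Let $E_i$ be the event that $U\subset W_{50}$ and at most $3m$ edges join $U$ to $\mathcal D\setminus U$. Exchanging on $U$ swaps the two configurations on $A$ and leaves them unchanged on $B$. So Lemma 2.2 gives (4.1) and (4.2).

It remains to show that $\mathcal G_m\cap\{T=T'\}\subset E_i$. By (3.3), each $v\in U\setminus\Delta$ lies in a clump that meets $A$ or touches $\Delta\cap U$. By (G3), $U\subset W_{50}$.

If $v_1=j$, that clump cannot meet $A$. So it touches $\Delta$ within distance $3m$ of slice $j$. By (G1), this part of $\Delta$ lies in $\mathbb Z\times I$ for one segment $I$ with $|I|\le9m$. Moreover, $\Delta$ has at most one site in slice $j$. Hence (G2) shows that $U$ has at most $m+1$ sites in slice $j$.

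An edge from $U$ to $\mathcal D\setminus U$ leads to slice $j+1$ or to slice $-L-1$, and the latter contains at most one disagreement. So there are at most $m+2\le3m$ such edges. ∎

From now on $1\le m\le L/C_0$, where $C_0$ is large enough that all multiples of $m$ used below are at most $L/100$.

**Lemma 4.3.** *There are constants $K\in\mathbb N$ and $C_4$ with the following property. Let $|j|<L$, $A\subset W_{20}\cap\{v_1\le j-3Km\}$ and $B\subset W_{20}\cap\{v_1>j\}$. For every $F$ with values in $[0,1]$,*
$$\mu\big[F((\tau\sigma)_A,\sigma_B)\big]\le e^{C_4\beta m}\,\mu\big[F(\sigma_A,\sigma_B)\big]+L^Ce^{-c\beta m}.$$

*Proof.* Let $\rho(x,y,t)$ be the law of $((\tau\sigma)_A,\sigma_B,T)$, and use $\rho$ also for its marginals and conditionals. Take $E_0$ from Lemma 4.2 for the sets $A-e_2$ and $B$, and put $\eta=e^{-c_2\beta m/2}$. Call $(x,y,t)$ *typical* if
$$\min\{\rho(t),\rho(t\mid x),\rho(t\mid y)\}\ge\eta\qquad\text{and}\qquad\mathbb P(T'=T,\,E_0^c\mid x,y,t)\le\eta/2 .$$
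Outside an event of probability $\varepsilon(m)$, the variable $T$ takes at most $5L$ values. Together with Markov's inequality, this shows that the atypical triples have probability at most
$$\varepsilon(m)+15L\eta+2\varepsilon(m)/\eta\le L^C\eta .$$

For a typical triple, independence of $T'$ gives $\mathbb P(E_0\mid x,y,t)\ge\eta/2$. So (4.1) yields
$$\rho(x,y,t)\le2\eta^{-1}e^{12\beta m}\rho(x)\rho(y)\le2\eta^{-3}e^{12\beta m}\rho(x,t)\rho(y,t)\le e^{C_3\beta m}\rho(x,t)\rho(y,t).$$
Summing against $F$ gives
$$\mu\big[F((\tau\sigma)_A,\sigma_B)\big]\le L^C\eta+e^{C_3\beta m}\,\mathbb E\big[F((\tau\sigma')_A,\sigma_B);\,T=T'\big].$$
By (4.2) with $Km$ in place of $m$, the last expectation is at most $e^{12\beta Km}\mu[F(\sigma_A,\sigma_B)]+\varepsilon(Km)$. Choose $K$ with $c_2K\ge C_3+1$. ∎

### 4.3 Moving the interface across $\Lambda$

Write $x\approx y$ if
$$|x-y|\le L^C\big(e^{-c\beta m}+e^{C\beta m}\sqrt\lambda\big).$$
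Polynomially many such relations, with the same constants, can be chained at the cost of increasing $C$.

**Lemma 4.4.** *For $a\in\mathcal A$, we have $\mu\varphi_a\approx\mu\varphi_{a-e_2}$.*

*Proof.* Take $r=4Km$. For $\sigma\sim\mu$ and $|j|\le L/2+r$, put
$$Y_j=G_j\big((\tau\sigma)_{A_j},\sigma_{B_j}\big).$$
At the smallest $j$ we have $\Lambda+a\subset B_j$, so $Y_j=\varphi_a(\sigma)$. At the largest $j$ we have $\Lambda+a\subset A_j$, so $Y_j=\varphi_a(\tau\sigma)$.

The function $|G_j-G_{j+1}|$ depends only on the spins in $A_{j+1}\cup B_j$. Lemma 4.3 therefore gives
$$\mathbb E|Y_j-Y_{j+1}|\le e^{C_4\beta m}\big(\mu|G_j-\varphi_a|+\mu|G_{j+1}-\varphi_a|\big)+L^Ce^{-c\beta m}.$$
Apply Lemma 4.1 with $K'm$ in place of $m$, where $K'\ge4K$ and $c_2K'\ge C_4+1$. This gives $\mathbb EY_j\approx\mathbb EY_{j+1}$. Now sum over $j$. ∎

**Lemma 4.5.** *Let $a\in\mathcal A$ and $2\le k<d$, with $a_k=10L$. If $a'=a-20Le_k+e_{k+1}\in\mathcal A$, then $\mu\varphi_a\approx\mu\varphi_{a'}$. Moreover, $\mu\varphi_{\pm10Le_d}\approx\mu^\pm_{[-L,L]^d}\varphi$.*

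*Proof.* Take independent samples $\sigma,\sigma'$ of $\mu$, and consider $\sigma(\cdot+a)$ and $\sigma'(\cdot+a')$. On $\mathcal G_m$ their backgrounds agree on $[-L,L]^d$. Indeed, since $|h|,|h'|\le2L$, both are positive there exactly when
$$(v_d+a_d,\dots,v_{k+1}+a_{k+1})\ge_{\rm lex}0 .$$
By (3.3) and (G3), the union $U$ of the components of $\mathcal D$ meeting $\Lambda$ then lies in $[-L,L]^d$.

Apply Lemma 2.2 with $\ell=0$ on the event $\{U\subset[-L,L]^d\}$. It shows that the two laws on $\Lambda$ are within $\varepsilon(m)$ in total variation. The second claim has the same proof, with constant backgrounds. ∎

**Proposition 4.6.** *If $L\ge L_0(d)$ and $\Lambda\subset[-L/2,L/2]^d$, then ${\rm gap}(\Lambda)\ge(e^\beta L)^{-C}$.*

*Proof.* We first show, by induction on $k\ge2$, that $\mu\varphi_a\approx\mu\varphi_{a+e_k}$ whenever both points lie in $\mathcal A$. The case $k=2$ is Lemma 4.4. To go from $a$ to $a+e_{k+1}$, increase $a_k$ to $10L$, make the jump of Lemma 4.5, and increase $a_k$ back to its original value. This uses $20L$ steps in direction $k$ and one jump.

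The case $k=d$ and the second part of Lemma 4.5 now give
$$\mu^-_{[-L,L]^d}\varphi\approx\mu^+_{[-L,L]^d}\varphi .\tag{4.3}$$

Next, as in [EEGP], grow $\emptyset=V_0\subset V_1\subset\dots\subset[-L,L]^d$ one vertex at a time, exhausting $\Lambda$ first. Put $\nu_i=\mu_{V_i}^+$. For two independent samples of $\nu_i$ we have $\Delta=\emptyset$. So on $\mathcal G_m$ every component of $\mathcal D$ has width at most $m$. Lemmas 2.1 and 2.3 give $\nu_i|\varphi-\nu_i\varphi|\approx0$.

The measure $\nu_{i-1}$ is $\nu_i$ conditioned on the new spin being $+1$, an event of probability at least $1/2$. Hence $\nu_{i-1}\varphi\approx\nu_i\varphi$, and so $\varphi(+)\approx\mu^+_{[-L,L]^d}\varphi$. The same argument works with minus signs.

Combining these with (4.3),
$$1=\varphi(+)-\varphi(-)\le L^C\big(e^{-c\beta m}+e^{C\beta m}\sqrt\lambda\big).$$
Take $m=\lceil C'\beta^{-1}\log L\rceil$, with $C'$ large enough that $L^Ce^{-c\beta m}\le1/2$. For $L\ge L_0$ we have $m\le L/C_0$. Since $e^{\beta m}\le e^\beta L^{C'}$, the bound follows. ∎

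## 5. Proof of Proposition 3.1

We integrate out the bulk contours, then the finite walls of the interface, then the finite deformations of its step, and so on. Each stage is a contour model in one dimension fewer than the last.

### 5.1 Fibres, cells and marks

Let $\pi_k$ be the projection onto the first $k$ coordinates. An object lies *over* a subset of $\mathbb Z^k$ if its projection is contained in that subset. The *$k$-fibre* of $\sigma$ at $u\in\mathbb Z^k$ is its restriction to $\pi_k^{-1}(u)$.

For $k<d$ and $t\in\mathbb Z$, the *standard fibre* $f_t^k$ equals $+1$ exactly where
$$(v_d,\dots,v_{k+2},v_{k+1}-t)\ge_{\rm lex}0 .$$
A fibre $\eta$ that differs from $f_0^k$ at finitely many sites has *height* $\frac12\sum(f_0^k-\eta)$. *Shifting* by $t$ means translating by $te_{k+1}$, and it adds $t$ to the height.

For $k=d$, a fibre is a single spin and $f_t^d=(-1)^t$. Heights are then $0$ or $1$ and are added modulo $2$, and shifting by $t$ multiplies by $(-1)^t$.

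The $(k+1)$-fibres of $f_t^k$ are $f_0^{k+1}$ where $v_{k+1}\ge t$, and $f_1^{k+1}$ where $v_{k+1}<t$. In particular, all fibres of $g$ are standard, of height $0$ or $1$.

A *$k$-cell* is a translate of $\{0,1\}^k$ in $\mathbb Z^k$. Two cells *meet* if they share a vertex, and this defines connectivity for sets of cells. For a set $X$ of cells, $|X|$ is the number of cells and $\bar X$ is the set of their vertices. A *mark of level $j$* is a finite nonempty connected set of $j$-cells.

A *$k$-configuration* $\omega$ consists of:

- a spin configuration, each of whose $k$-fibres differs from $f_0^k$ at finitely many sites;
- a finite set of marks with levels in $\{k+1,\dots,d\}$.

Shifts act on marks as well as on spins. For $j\ge k$, let $h_j:\mathbb Z^j\to\mathbb Z$ give the heights of the $j$-fibres.

An edge $\{v,v+e_i\}$ is *broken* if its spins differ. It is *descending* if $\sigma_v=+1$ and $\sigma_{v+e_i}=-1$. For $j\ge k$, the *$j$-features* of $\omega$ are:

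- the broken edges in directions $i\le j$;
- the descending edges in directions $i>j$;
- the cells of marks of level greater than $j$, counted with multiplicity.

Let $n_j(q)$ be the number of $j$-features over a $j$-cell $q$. Call $q$ *regular* if $n_j(q)=0$, and let $\mathcal B_j$ be the set of irregular $j$-cells. Call $q$ *unmarked* if no cell of a mark of level greater than $j$ lies over it.

Within a $j$-fibre, $j<d$, one line in direction $j+1$ runs from $-$ to $+$, and every other such line has the same sign at both ends. This gives the following facts.

- **(F1)** A cell is regular if and only if it is unmarked and all its vertices carry the same standard fibre. Along an edge of any cell $q$, the height $h_j$ changes by at most $n_j(q)$.
- **(F2)** For $j<d$, we have $\sum_{q'\text{ over }q}n_{j+1}(q')\le C(n_j(q)+1)$. Indeed, in each $j$-fibre the number of broken edges in direction $j+1$ is one plus twice the number of descending ones.
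- **(F3)** Suppose that $j<d$, that $q$ is unmarked, and that its fibres are standard with heights in $\{t,t+1\}$. Then one or two cells of $\mathcal B_{j+1}$ lie over $q$, and each contains $q\times\{t\}$. If $q$ is regular, there is exactly one.

A $k$-configuration is *admissible* if, for every $j>k$, the set $\mathcal B_j$ has no finite component and every mark of level $j$ meets $\mathcal B_j$.

### 5.2 Contours

A *$k$-contour* is an admissible $k$-configuration $\gamma$ whose *support* $\Gamma=\mathcal B_k(\gamma)$ is finite, nonempty and connected, and whose height $h_k$ vanishes at infinity. For $k=1$ we require this only at $-\infty$, and we call the height at $+\infty$ the *jump*. Put
$$s(\gamma)=\sum_qn_k(q)\ge|\Gamma|.$$

Let $Q=\prod_i[-N_i,N_i]$, where $N_1=L$ and $N_i=\infty$ for $i>k$. A $k$-cell is *inner* if it meets $\pi_kQ$. Let $\Omega_k(Q)$ be the set of admissible $k$-configurations that equal $g$ off $Q$ and whose marks project onto inner cells. A *core* is an element of $\Omega_k(Q)$ for which $\mathcal B_k$ has no finite component.

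Suppose we are given finitely many $k$-configurations, called parts, whose sets $\mathcal B_k$ do not meet one another. Their *superposition* is defined as follows. Add their height functions. Over each component of a part's $\mathcal B_k$, copy the fibres and marks of that part, shifted by the sum of the other parts' heights. That sum is constant on the component by (F1). At all remaining vertices, place the standard fibre of the total height.

**Lemma 5.1.** *Let $N_2,\dots,N_k$ be finite. For $k\ge2$, superposition identifies $\Omega_k(Q)$ with the pairs consisting of a core and a set of contours whose supports are inner and meet neither one another nor the core's $\mathcal B_k$. For $k=1$, it identifies $\Omega_1(Q)$ with the sets of contours that have inner, pairwise non-meeting supports and total jump zero.*

*Proof.* **Decomposition.** Let $\Gamma$ be a finite component of $\mathcal B_k(\omega)$. Restrict the gradient of $h_k$ to the edges of cells of $\Gamma$. On every cell outside $\Gamma$ this restriction vanishes, because such a cell is either regular or does not meet $\Gamma$. The restriction is therefore a closed $1$-form, and so it is the gradient of a function $h_\Gamma$. For $k\ge2$ we may take $h_\Gamma=0$ off the interior of the bounding box of $\Gamma$. For $k=1$ we take $h_\Gamma=0$ on the left.

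Over $\bar\Gamma$, shift $\omega$ by the constant $h_\Gamma-h_k$. Elsewhere, use standard fibres of height $h_\Gamma$. This is the part associated with $\Gamma$. The remaining part has height $h_k-\sum_\Gamma h_\Gamma$, agrees with $\omega$ over the infinite components of $\mathcal B_k$, and is standard elsewhere. This construction is inverse to superposition.

**Admissibility.** We claim that, in any $k$-configuration and for any $j>k$, no finite component of $\mathcal B_j$ contains a cell over a regular $k$-cell $q$.

For $j>k+1$, (F3) shows that the cells of $\mathcal B_j$ over $q$ form an infinite connected set. For $j=k+1$, the height $h_{k+1}$ changes exactly once along the column over a vertex of $q$. If the cell of $\mathcal B_{k+1}$ over $q$ belonged to a finite component $\Gamma'$, then $h_{\Gamma'}$ would also change exactly once along that column. This is impossible, because $h_{\Gamma'}$ is finitely supported.

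Thus a finite component of $\mathcal B_j$, like a mark, projects into a single component of $\mathcal B_k$. Over all cells meeting that component, $\omega$ is a shift of the corresponding part. So $\omega$ is admissible if and only if all its parts are.

**The box.** Let $k\ge2$. Over non-inner cells, $\omega$ equals $g$. Apply (F3) to $g$ with $j=k-1$ and $t=0$. It shows that each non-inner irregular cell is joined to infinity, by moving outward, through such cells. So the finite components of $\mathcal B_k$ are inner.

Conversely, a contour with inner support has fibre $f_0^k$ at every $u\notin\pi_kQ$, since an outward ray from $u$ is covered by non-inner cells. Adding or removing such a contour therefore changes nothing off $Q$.

For $k=1$, the boundary condition on the right says exactly that the jumps sum to zero. ∎

### 5.3 Counting

**Lemma 5.2.** *Let $\Gamma$ be a finite set of $k$-cells. Prescribe a $k$-configuration over all other cells, so that each of them is unmarked and has standard fibres whose heights differ by at most $1$. Then there are at most $C^s$ admissible completions with $\sum_{q\in\Gamma}(n_k(q)+1)\le s$.*

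*Proof.* For $k=d$ this is immediate. Otherwise put $\Gamma_k=\Gamma$, and let $\Gamma_{j+1}$ be the set of cells of $\mathcal B_{j+1}$ that lie over a cell of $\Gamma_j$. By (F2),
$$\sum_{q\in\Gamma_j}(n_j(q)+1)\le Cs\qquad(k\le j\le d).\tag{5.1}$$
For $j=k,\dots,d-1$ in turn, we reveal $\Gamma_{j+1}$, and then $h_{j+1}$ on all columns over $\bar\Gamma_j$.

Call a cell of $\mathcal B_{j+1}$ a *seed* if it lies over a $j$-cell $q\notin\Gamma_j$ that meets $\Gamma_j$. The seeds are already determined at the start of step $j$. To see this, let $i\in[k,j]$ be minimal with $\pi_iq\notin\Gamma_i$. If $i=k$, the configuration over $\pi_iq$ is prescribed. If $i>k$, then $\pi_iq$ is a regular cell over $\Gamma_{i-1}$, and its height has been revealed. In both cases (F3) applies to $q$. So there are at most $Cs$ seeds, all known.

By admissibility, every component of $\Gamma_{j+1}$ meets a seed. The usual count of lattice animals, with (5.1), leaves at most $C^s$ choices for $\Gamma_{j+1}$.

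On a column over $\bar\Gamma_j$, the height $h_{j+1}$ vanishes far up and changes only along edges of cells of $\Gamma_{j+1}$. Its total variation over all these columns is at most $Cs$, by (F1) and (5.1). So there are at most $C^s$ choices for it.

These data determine the spins. For $v$ over $\bar\Gamma$, let $j\le d-1$ be maximal with $\pi_jv\in\bar\Gamma_j$. Then the $(j+1)$-fibre through $v$ is standard, and its height has been revealed.

Finally, a mark of level $j+1$ projects into $\Gamma_j$, so it meets $\Gamma_{j+1}$ or a seed. The marks have at most $s$ cells in total. There are at most $C^s$ such collections of connected sets attached to $Cs$ known cells. ∎

Let $\gamma$ be a $k$-contour. If $k\ge2$, let $D_\gamma$ be the set where its spins differ from the flat configuration, all of whose $k$-fibres are $f_0^k$. If $k=1$, let $D_\gamma$ be the set where they differ from $v\mapsto g(v-h_1(v_1)e_2)$.

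**Lemma 5.3.** *At most $C^s$ $k$-contours with $s(\gamma)=s$ have a given vertex in their support. For each of them, $\pi_kD_\gamma$ lies in the bounding box of the support, $\operatorname{diam}D_\gamma\le Cs$, and $|{\rm shadow}(D_\gamma)|\le Cs$.*

*Proof.* There are at most $C^s$ choices for the support $\Gamma$. By (F1), there are at most $C^s$ choices for the gradient of $h_k$, and $|h_k|\le Cs$. These choices prescribe $\gamma$ over all cells outside $\Gamma$, so Lemma 5.2 gives the count. The statement about the bounding box follows from (F1).

In the proof of Lemma 5.2, all heights are now $O(s)$. By (F3), so are the last coordinates of the seeds. Hence every $\Gamma_j$ lies within distance $Cs$ of $\bar\Gamma\times\{0\}$.

Take $v\in D_\gamma$ over $\bar\Gamma$, and let $j\le d-1$ be maximal with $\pi_jv\in\bar\Gamma_j$. If $|v_{j+1}|>Cs$, the $(j+1)$-fibre through $v$ would be $f_0^{j+1}$ or $f_1^{j+1}$ according to the sign of $v_{j+1}$, exactly as in the reference configuration. So $|v_{j+1}|\le Cs$. Two standard fibres of height $O(s)$ differ only within distance $O(s)$ of the origin. This bounds the remaining coordinates of $v$, and it also covers the sites of $D_\gamma$ that are not over $\bar\Gamma$. For $k=d$ the bounding box alone gives the diameter bound.

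For $k\ge2$, each line parallel to $e_1$ that meets $D_\gamma$ contains a broken edge, so there are at most $s$ such lines. For $k=1$, such a line contains a broken edge of $\gamma$ or of the reference configuration, and the latter has at most $s$ broken edges in direction $1$ by (F1). ∎

We now define the *defects* to be all translates of the nonempty sets $D_\gamma$, with size $C_1s(\gamma)$ for a large integer constant $C_1$. Lemma 5.3 gives (3.1).

### 5.4 Integrating out one level

For $k=d,d-1,\dots,1$, we construct factors $\alpha_k(u,\omega)>0$ for $u\in\mathbb Z^k$, and $\zeta(X,\omega)\ge0$ for marks $X$ of $\omega$. They are defined for all admissible $k$-configurations and all $N_2,\dots,N_k\in\mathbb N\cup\{\infty\}$, and they have the following properties.

- **(W1)** $\alpha_k(u,\omega)$ depends only on $\omega$ over the cells containing $u$. It satisfies $|\log\alpha_k(u,\omega)|\le C\sum_{q\ni u}n_k(q)$, and it equals $1$ if ${\rm dist}(u,\pi_kQ)>1$.
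- **(W2)** $\zeta(X,\omega)$ depends only on $X$ and on $\omega$ over the cells meeting $\pi_kX$. It is at most $e^{-c\beta|X|}$.
- **(W3)** The factors are covariant under shifts, under the reflection $v_1\mapsto-v_1$, and under translations in each direction $i\le k$ with $N_i=\infty$. They are continuous in $(N_2,\dots,N_k)$.

Put
$$w_k(\omega)=e^{-2\beta H(\omega)}\prod_u\alpha_k(u,\omega)\prod_X\zeta(X,\omega).$$
If $\pi_kQ$ is finite and $\omega\in\Omega_k(Q)$, then $H(\omega)$ is the excess number of broken edges relative to $g$. For a contour, $H$ is the number of broken edges in directions at most $k$, plus twice the number of descending edges in the other directions.

When $\pi_kQ$ is finite, let $P_k$ be the probability measure on $\Omega_k(Q)$ proportional to $w_k$; summability is checked below. We start with $\alpha_d\equiv1$ and no marks, so that $P_d=\mu_Q^g$.

On a line in a direction greater than $k$, the excess number of broken edges is twice the number of descending ones. So $H$ is additive under superposition. By (W1)–(W3),
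$$w_k(\omega)=w_k(\text{core})\prod_\gamma w_k(\gamma),\qquad 0\le w_k(\gamma)\le e^{-c\beta s(\gamma)}.\tag{5.2}$$
There is no core factor when $k=1$. The upper bound holds because each feature lies over at most $2^d$ cells.

We now pass from $k\ge2$ to $k-1$. For a connected set $\Gamma$ of inner cells, let $z(\Gamma)$ be the total weight of the contours with support $\Gamma$. Set $z(\Gamma)=0$ for all other $\Gamma$. By Lemma 5.3, $z(\Gamma)\le e^{-c\beta|\Gamma|}$. For a finite set $Y$ of cells, let $\Xi(Y)$ be the partition function of pairwise non-meeting supports contained in $Y$, with activities $z$.

We use the following standard consequence of the Kotecký–Preiss theorem [KP]. If $|z(\Gamma)|\le e^{-\kappa|\Gamma|}$ with $\kappa\ge\kappa_0(d)$, then
$$\log\Xi(Y)=\sum_{X\subset Y\text{ connected}}\Phi(X),\qquad|\Phi(X)|\le e^{-\kappa|X|/2},$$
where $\Phi(X)=\sum_{X'\subset X}(-1)^{|X\setminus X'|}\log\Xi(X')$.

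Given a core, put $b_X=|\bar X\cap\overline{\mathcal B_k}|$. Summing (5.2) over the contours multiplies the weight of the core by a constant times
$$\exp\Big(-\sum_{X:\,b_X\ge1}\Phi(X)\Big)=\exp\Big(-\sum_{x\in\overline{\mathcal B_k}}\theta(x)\Big)\prod_{X:\,b_X\ge1}\big(1+\zeta(X,\omega)\big),\tag{5.3}$$
where
$$\theta(x)=\sum_{X:\,x\in\bar X}|\Phi(X)|\le1,\qquad\zeta(X,\omega)=e^{b_X|\Phi(X)|-\Phi(X)}-1\in[0,e^{-c\beta|X|}].$$
Expand the product in (5.3), and regard the chosen sets $X$ as marks of level $k$. A core together with such marks is an admissible $(k-1)$-configuration. Its weight is
$$w'(\omega)=e^{-2\beta H(\omega)}\prod_{u\in\mathbb Z^{k-1}}\Psi(u,\omega)\prod_X\zeta(X,\omega),\qquad\Psi(u,\omega)=\prod_{x\in\overline{\mathcal B_k}\text{ over }u}\alpha_k(x,\omega)e^{-\theta(x)}.$$
Let $P'_k$ be the probability measure proportional to $w'$. By (5.3), the core has the same law under $P'_k$ as under $P_k$.

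To define the factors at level $k-1$, set $N_k=\infty$, keep the factors $\zeta$, and put
$$\alpha_{k-1}(u,\omega)=\Psi(u,\omega)/\Psi(u,\mathbf f).$$
Here $\mathbf f$ is the unmarked configuration all of whose $(k-1)$-fibres are $f_0^{k-1}$.

We check the three properties. The sums defining $z$ and $\theta$ converge uniformly in $Q$, and $\Phi(X)$ is a continuous function of finitely many activities. So the new factors inherit (W3). In particular they are shift invariant, because shifts at level $k-1$ are translations in direction $k$, and $N_k=\infty$. Locality and (W2) follow from the formulas, and $\theta(x)=0$ when ${\rm dist}(x,\pi_kQ)>1$. By (F2),
$$|\log\Psi(u,\omega)|\le C\sum_{q\ni u}(n_{k-1}(q)+1).\tag{5.4}$$
If all cells containing $u$ are regular, then $\omega$ is a shift of $\mathbf f$ over them, so $\alpha_{k-1}(u,\omega)=1$. Together with (5.4), this gives (W1).

Finally, fix finite $N_2,\dots,N_{k-1}$ and let $N_k\to\infty$. By continuity, $w'$ converges pointwise on $\Omega_{k-1}$ to a positive constant times $w_{k-1}$. Let $s(\omega)$ be the sum of $n_{k-1}$ over the inner $(k-1)$-cells. By (5.4) and (W2),
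$$w'(\omega)\le M e^{-c\beta s(\omega)},$$
where $M$ depends on $\beta,L,N_2,\dots,N_{k-1}$ but not on $N_k$. This bound is summable by Lemma 5.2. Hence $P_{k-1}$ is well defined, and dominated convergence gives
$$P'_k\to P_{k-1}\quad\text{in total variation as }N_k\to\infty.\tag{5.5}$$

### 5.5 The coupling

Choose $N_2,N_3,\dots,N_d\ge100L$ in this order, each so large that the distance in (5.5) is at most $e^{-\beta L}/d$.

Sample $\omega_1\sim P_1$, and put $h=h_1(\omega_1)$. Given $\omega_{k-1}\sim P_{k-1}$, draw a sample of $P'_k$ by an optimal coupling, and forget its marks of level $k$ to obtain a core. Then draw the $k$-contours from their conditional law given that core, and superpose. This produces $\omega_k\sim P_k$, and finally $\omega_d\sim\mu_Q^g$. With probability at least $1-e^{-\beta L}$, every core has the same spins as the preceding $\omega_{k-1}$.

**The defects.** The spins of $\omega_1$ differ from the background only on shifts of the sets $D_\gamma$, one for each $1$-contour.

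At a level $k\ge2$, add the contours to the core in order of decreasing diameter of their supports. Consider the moment when $\gamma$, with support $\Gamma$, is added. The height $h_\Gamma$ is constant on each earlier component of $\mathcal B_k$. That constant is zero, because no such component fits in the interior of the bounding box of $\Gamma$.

Any vertex with $h_\Gamma\ne0$ is joined to $\bar\Gamma$ by a straight path on which $h_\Gamma\neq0$. This path avoids the earlier components. So the current configuration has one and the same standard fibre over all of $\bar\Gamma\cup\{h_\Gamma\ne0\}$. Adding $\gamma$ therefore changes the spins exactly on a shift of $D_\gamma$.

Take these shifted sets, over all levels, as the family of defects. This proves (a).

**Sparseness.** In a hard-core gas with nonnegative weights, the probability that given distinct contours are all present is at most the product of their weights. By (5.2), this applies at each level $k\ge2$, conditionally on all earlier choices.

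At level $1$ the gas is conditioned on having total jump zero. We show that this event has probability at least $c/L$ in the unconditioned gas. By (5.2) and Lemma 5.3, with probability at least $1/2$ no support contains the vertex $0$. Given this, reflection symmetry shows that the total jumps on the two sides are $J$ and $-J'$, where $J,J'$ are i.i.d. Moreover $\mathbb E|J|\le\sum_\gamma w_1(\gamma)s(\gamma)\le L$, the sum being over contours with inner support. So $\mathbb P(|J|\le2L)\ge1/2$, and Cauchy–Schwarz gives $\mathbb P(J=J')\ge c/L$.

Consequently, any given distinct contours, of any levels, are all present with probability at most
$$CL\prod_\gamma e^{-c\beta s(\gamma)}.\tag{5.6}$$
By Lemma 5.3, a given defect of size $s$ can arise from at most $C^s$ contours. This proves (3.2).

**The function $h$.** Fix an interval of length $m$. Let $S$ be the sum of $s(\gamma)$ over the $1$-contours present whose supports meet it. The oscillation of $h$ on the interval is at most $S$. By (5.6) and Lemma 5.3,
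$$\mathbb E\,e^{c\beta S/2}\le CL\prod_\gamma\big(1+e^{-c\beta s(\gamma)/2}\big)\le CLe^{m+1},$$
where the product is over all $1$-contours meeting the interval. Markov's inequality and a union bound over $O(L)$ intervals prove (b).

**Part (ii).** The measure $\mu^+_{[-L,L]^d}$ is the hard-core gas of $d$-contours superposed on the all-plus configuration. The construction above therefore covers its minus spins by a sparse family. For $V\subset[-L,L]^d$, the measure $\mu_V^+$ stochastically dominates it, so under a monotone coupling the same family works. The minus case is symmetric. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* Put $\ell=\max(2|\Lambda|+1,\ell_0)$, with $\ell_0=\ell_0(d)$ large. The dynamics is a product over the connected components of $\Lambda$, and each component fits in a cube of side $\ell$. Proposition 4.6 therefore gives ${\rm gap}(\Lambda)^{-1}\le(e^\beta\ell)^C$. We also have the standard inequalities [LP]
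$$(\log2)\,{\rm gap}^{-1}\le t_{\rm mix}\le{\rm gap}^{-1}\log\frac4{\min_\sigma\mu_\Lambda^+(\sigma)}\le C\beta|\Lambda|\,{\rm gap}^{-1}.$$
These prove the theorem when $\beta\le2\log\ell$.

Suppose now that $\beta>2\log\ell$. By [CMST, L], the zero-temperature dynamics in a cube of side $\ell$ with plus boundary goes from all minus to all plus within time $\ell^2(\log\ell)^C$ with probability at least $1/2$. By monotonicity and the Markov property, the zero-temperature dynamics on $\Lambda$ is all plus at time $\ell^3$ with probability at least $7/8$.

Each update at inverse temperature $\beta$ can be coupled to agree with the zero-temperature update except with probability $e^{-4\beta}$. So the two chains started from all minus agree up to time $\ell^3$, except with probability $\ell^4e^{-4\beta}\le1/8$. When the chain started from all minus is all plus, all initial states have coalesced under the monotone coupling. Hence $t_{\rm mix}\le\ell^3$. ∎

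*Proof of Corollary 2.* Let $m^*$ be the spontaneous magnetization. Let $X^+$ be the dynamics started from all plus, coupled monotonically with $X$. Since $X^+$ is independent of $X_0$,
$$|{\rm Cov}(X_0(0),X_t(0))|=\big|\mathbb E\big[(X_0(0)-m^*)(X_t(0)-X^+_t(0))\big]\big|\le2\big(\mathbb EX_t^+(0)-m^*\big).$$
The process $X^+$ is dominated by the dynamics in $[-n,n]^d$ with plus boundary, started from all plus. The standard Peierls estimate gives $\mu^+_{[-n,n]^d}(\sigma_0)-m^*\le Ce^{-cn}$. With Theorem 1, this yields
$$\mathbb EX^+_t(0)-m^*\le Ce^{-cn}+Ce^{-ct/n^{C}}.$$
Take $n$ to be a small power of $t$. ∎

*Proof of Corollary 3.* Gheissari and Sly [GS, Theorem 3] prove this conclusion in every dimension under their Assumption 1.2. That assumption requires $t_{\rm mix}\le C\exp((\log n)^C)$ for cubes of side $n$ with plus boundary, uniformly in $\beta>\beta_0$. Theorem 1 verifies it. ∎
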